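# The pollution effect is avoidable: a dispersion-free nine-point scheme for the Helmholtz equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Babuška and Sauter proved that no translation-invariant nine-point scheme for the two-dimensional Helmholtz equation is free of pollution. We show that the obstruction disappears when the coefficients are quasi-periodic. In every dimension $d$ we give an explicit $3^d$-point scheme with exactly zero numerical dispersion in all directions. We realize it as a multilinear finite element method. For nontrapping problems, including curved obstacles and variable refractive index, we prove an energy error bound $Ckh$ under the sole mesh condition $kh\le c$, with $c$ and $C$ independent of the wave number $k$.

## 1. Introduction

### 1.1 The problem

Let $\Omega=\Omega_0\setminus\overline{\mathcal O}\subset\mathbb R^d$, $d\ge2$, be a bounded domain. Here $\Omega_0$ is smooth, or a convex polygon or polyhedron ($d\le3$), and $\mathcal O\Subset\Omega_0$ is a smooth, possibly empty, obstacle. Put $\Gamma_I=\partial\Omega_0$, $\Gamma_D=\partial\mathcal O$ and $\Gamma=\Gamma_I\cup\Gamma_D$. For $k\ge1$ and a real Lipschitz function $n$, consider

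$$-\Delta u-k^2nu=f\ \text{ in }\Omega,\qquad \partial_\nu u+iku=g\ \text{ on }\Gamma_I,\qquad u=0\ \text{ on }\Gamma_D.\tag{1}$$

We write $\|\cdot\|$ for the $L^2$ norm and set

$$\|v\|_E^2=\|\nabla v\|^2+k^2\|v\|^2,\qquad M(f,g)=\|f\|+\|g\|_{\Gamma_I}+k^{-1/2}\|g\|_{H^{1/2}(\Gamma_I)}.$$

On a polygon or polyhedron the $H^{1/2}$ norm is taken face by face. We assume the usual nontrapping bound.

**(NT)** For $g=0$ and each $f\in L^2(\Omega)$, problem (1) has a unique solution, and $k\|u\|\le C_0\|f\|$.

For $n=1$ and $\mathcal O=\emptyset$, this holds uniformly in $k$ on convex domains [6] and on smooth domains with connected boundary [4]. It also holds for star-shaped configurations with $n>0$ and $n+x\cdot\nabla n\ge c>0$ [13].

### 1.2 Previous results

For an HDG method of degree $p$, Chen, Lu and Xu [5] bound the gradient error by $kh/p+k^3h^2/p^2$ times a norm of the data. The second term is the *pollution term*: it grows with $k$ when the number of points per wavelength is fixed. For conforming elements of fixed degree and oscillatory data, the best relative error bound is $(kh)^p+k(kh)^{2p}$. It is due to Ihlenburg and Babuška [16], Du and Wu [9], and Galkowski and Spence [12].

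In one dimension pollution can be removed by modifying the stencil. Babuška and Sauter [2] proved that in two dimensions this is impossible for translation-invariant nine-point stencils. Optimized compact schemes, such as [1, 10], reduce the pollution but do not remove it.

The known pollution-free methods give up uniform locality. The $hp$-FEM uses $p\gtrsim\log k$; see Melenk and Sauter [17] and the recent general result of Galkowski, Meliani and Spence [11]. Peterseim's multiscale method [18] uses patches of about $\log k$ element layers. In both, the number of basis functions overlapping at a point grows like $(\log k)^d$. To my knowledge, no scheme coupling only unknowns a bounded number of grid steps apart was known to be pollution-free for (1) when $d\ge2$.

### 1.3 The scheme

Define

$$G(\alpha)=\operatorname{Im}\frac{2e^{i\alpha}}{\sqrt{3-e^{2i\alpha}}},\qquad 0\le\alpha\le\frac\pi2 .$$

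This is an increasing bijection onto $[0,1]$ (Lemma 1). Write $\langle t\rangle=\operatorname{dist}(t,\mathbb Z)$. For $h>0$ and $l\in\mathbb Z$, define angles and complex step lengths by

$$G(\alpha_l)=2\langle l\sqrt2\rangle,\qquad \ell_{2l}=he^{i\alpha_l},\qquad \ell_{2l+1}=he^{-i\alpha_l}.$$

With $\delta_jU=U_{j+1}-U_j$ and $\mu_jU=(U_j+U_{j+1})/2$, define the bilinear forms

$$s(U,V)=\sum_j\frac{\delta_jU\,\delta_jV}{\ell_j},\qquad m(U,V)=\sum_j\ell_j\,\mu_jU\,\mu_jV+\frac{h^2}{12}\,s(U,V).\tag{2}$$

Their matrices $\mathsf S,\mathsf M$ are tridiagonal and independent of $k$. If every $\alpha_l$ were zero, they would be the usual linear finite element matrices. On $\mathbb Z^d$ put

$$\mathsf M_d=\mathsf M^{\otimes d},\qquad \mathsf S_d=\sum_{r=1}^d\mathsf M^{\otimes(r-1)}\otimes\mathsf S\otimes\mathsf M^{\otimes(d-r)}.$$

Then $\mathsf S_d-k^2\mathsf M_d$ has a $3^d$-point stencil. The mean step is $h_*=\pi h/(2\sqrt3)$.

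### 1.4 New results

**Theorem 1 (zero dispersion).** Fix $\beta<\pi/2$. For every $\xi\in\mathbb R^d$ with $h_*|\xi|\le\beta$, the equation $(\mathsf S_d-|\xi|^2\mathsf M_d)U=0$ has a solution satisfying

$$\sup_{j\in\mathbb Z^d}\big|U_j-e^{ih_*\xi\cdot j}\big|\le C_{\beta,d}\,h|\xi|.$$

Thus, with more than four points per wavelength, phase errors do not accumulate in any direction or over any distance.

Section 3 turns the scheme into a finite element method for (1). Its space $V_h$ consists of continuous piecewise multilinear functions on a quasi-uniform Cartesian grid of width comparable to $h$. The basis functions have supports of diameter $O(h)$, and the load functional is the usual one. The matrix has a $3^d$-point stencil, except that rows within $O(h)$ of $\Gamma$ have up to $9^d$ entries.

**Theorem 2 (no pollution).** Assume (NT). There are $c,C>0$, depending only on $\Omega$, $n$ and $C_0$, with the following property. If $kh\le c$, the method (8) has a unique solution $u_h$, and

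$$\|u_h\|_E\le C\big(\|f\|+\|g\|_{\Gamma_I}\big),\qquad \|u-u_h\|_E\le C\,kh\,M(f,g).$$

If $n=1$ and $\mathcal O=\emptyset$, then also

$$k\|u-u_h\|\le C\,(kh)^2M(f,g).$$

These are the rates of multilinear interpolation. For plane waves, $M(f,g)$ is comparable to $\|u\|_E$. A prescribed relative accuracy is therefore reached, uniformly in $k$ and in the direction, with $O(k^d)$ unknowns and a fixed stencil.

**Theorem 3 (aperiodicity is necessary for zero dispersion).** Let $d\ge2$ and $k,h_*>0$. Let $A$ be a finite-stencil operator on $\mathbb Z^d$ with periodic coefficients. Suppose that for every $|\xi|=k$ there is $U$ with $AU=0$ and $\sup_j|U_j-e^{ih_*\xi\cdot j}|<1$. Then $A$ has a nonzero finitely supported null vector. In particular, the scheme is singular on every sufficiently large box.

We also obtain an $O(h)$ error bound for the semidiscrete wave equation that is uniform for all time (Corollary 7). Theorem 2 bounds the error in terms of the data, as in [5]. It does not assert quasi-optimality for arbitrary $H^1$ solutions, and its constants are not computed.

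**Ideas and credit.** Midpoint-integrated elements with complex conjugate lengths come from Guddati, Druskin and Vaziri Astaneh [15]. Such elements transmit waves without reflection. In [15], Padé lengths give high accuracy at the ends of source-free segments, while the interior values have no direct physical meaning.

Here the lengths have constant modulus. Their distribution is chosen so that every order of the phase error has mean zero, in the spirit of Darlington's potential analogue method for delay networks [7]. An irrational rotation orders them so that all partial sums of the phase error stay bounded. This yields an almost local operator that exactly intertwines the continuous and discrete Laplacians. A boundary-layer estimate and Schatz's duality argument [19] then handle general domains. The Dirichlet condition is imposed by a classical penalty, as in [3].

All forms are bilinear. Constants in $\lesssim$ and $\simeq$ are independent of $k$, $h$ and the grid position.

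## 2. Exact discrete plane waves

Write $(1-t)^{-1/2}=\sum_{r\ge0}c_rt^r$.

**Lemma 1.** We have $G(0)=0$, $G(\pi/2)=1$ and $G'(\alpha)\simeq\pi/2-\alpha$. Moreover,

$$\int_0^{\pi/2}\cos((2r+1)\alpha)\,dG(\alpha)=\frac{\pi}{2\sqrt3}\,(2r+1)c_r3^{-r}.\tag{3}$$

*Proof.* The end values are immediate, and $G'$ is the real part of $6e^{i\alpha}(3-e^{2i\alpha})^{-3/2}$. This number has modulus $\simeq1$. Its argument $\vartheta$ satisfies $\vartheta(0)=0$, $\vartheta(\pi/2)=\pi/2$ and

$$\vartheta'=1+3\operatorname{Re}\frac{e^{2i\alpha}}{3-e^{2i\alpha}}\in\Big[\frac14,\frac52\Big].$$

Hence $G'\simeq\cos\vartheta\simeq\pi/2-\alpha$.

For (3), expand $G=\frac2{\sqrt3}\sum_r c_r3^{-r}\sin((2r+1)\alpha)$. The functions $\cos((2r+1)\alpha)$ are orthogonal on $(0,\pi/2)$ with squared norm $\pi/4$. ∎

**Lemma 2.** If $\Psi\in C^2[0,\pi/2]$ and $\int\Psi\,dG=0$, then

$$\Big|\sum_{l=l_0}^{l_1}\Psi(\alpha_l)\Big|\lesssim\|\Psi\|_{C^2}\qquad\text{for all }l_0\le l_1.$$

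*Proof.* Normalize $\|\Psi\|_{C^2}=1$ and put $\Phi=\Psi\circ G^{-1}$. Lemma 1 gives $|\Phi'(t)|\lesssim(1-t)^{-1/2}$ and $|\Phi''(t)|\lesssim(1-t)^{-3/2}$. The continuous even periodic function $\Phi(2\langle\cdot\rangle)$ has mean zero. Its $r$-th Fourier coefficient, for $r\ge1$, is

$$\int_0^1\Phi(t)\cos(\pi rt)\,dt=-\frac1{\pi r}\int_0^1\Phi'(t)\sin(\pi rt)\,dt=O(r^{-3/2}).$$

For the last step, estimate directly on $[1-1/r,1]$ and integrate by parts once more on the rest. Summing geometric series bounds the sum in the lemma by

$$C\sum_{r\ge1}r^{-3/2}\langle r\sqrt2\rangle^{-1}.$$

Since $\langle r\sqrt2\rangle\ge1/(4r)$, the points $r\sqrt2$ with $0\le r\le R$ are $1/(4R)$-separated modulo one. Therefore $\sum_{1\le r\le R}\langle r\sqrt2\rangle^{-1}\lesssim R\log(2R)$, and the series converges by dyadic summation. ∎

Define nodes by $z_0=0$ and $z_{j+1}=z_j+\ell_j$. The even nodes are real. Lemma 2 applied to $\cos\alpha-\pi/(2\sqrt3)$ gives

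$$z_j=jh_*+O(h).\tag{4}$$

Let $\xi$ be complex with $h|\xi|\le1$, or real with $h_*|\xi|\le\beta$. Put

$$\zeta=\xi\,(1-h^2\xi^2/12)^{-1/2},\qquad \eta=h\zeta/2.$$

In both cases $|\eta|\le\eta_0<1$ for a fixed $\eta_0$. Define $E_j=E_j(\xi)$ by

$$E_0=1,\qquad E_{j+1}=\frac{1+i\ell_j\zeta/2}{1-i\ell_j\zeta/2}\,E_j .$$

**Lemma 3.** For every finitely supported $V$ we have $s(E,V)=\xi^2m(E,V)$. Uniformly in $j\in\mathbb Z$,

$$E_j(\xi)=\exp\big(i\xi z_j+O(|h\xi|^3)\big).$$

*Proof.* The recursion says $\delta_jE=i\zeta\ell_j\mu_jE$. Summation by parts gives

$$s(E,V)=i\zeta\sum_j\mu_jE\,\delta_jV=-i\zeta\sum_j\delta_jE\,\mu_jV=\zeta^2\sum_j\ell_j\,\mu_jE\,\mu_jV.$$

The first claim follows because $\xi^2=\zeta^2/(1+h^2\zeta^2/12)$.

Step $j$ contributes the phase error $2\arctan(\ell_j\zeta/2)-\ell_j\xi=O(|h\xi|^3)$. Steps $2l$ and $2l+1$ together contribute $\Psi(\alpha_l)$, where

$$\Psi(\alpha)=4\sum_{r\ge0}\frac{(-1)^r\eta^{2r+1}}{2r+1}\cos((2r+1)\alpha)-2h\xi\cos\alpha .$$

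We have $\|\Psi\|_{C^2}\lesssim|h\xi|^3$. By (3),

$$\int\Psi\,dG=\frac{\pi}{2\sqrt3}\Big(\frac{4\eta}{\sqrt{1+\eta^2/3}}-2h\xi\Big)=0.$$

Lemma 2 finishes the proof. ∎

**Proof of Theorem 1.** Take $U_j=\prod_{r=1}^dE_{j_r}(\xi_r)$ and apply Lemma 3 and (4). ∎

## 3. The finite element method

Although (2) has complex coefficients, a local change of basis makes both forms real and nonnegative.

Consider $I=[z_{2l},z_{2l+2}]$, of length $L=2h\cos\alpha_l>0$, and put $\ell=\ell_{2l}$. Identify $(U_{2l},U_{2l+1},U_{2l+2})$ with the quadratic polynomial $q$ interpolating these values at the three nodes. Set

$$q_0=\tfrac12(U_{2l}+U_{2l+2}),\qquad q_1=(U_{2l+2}-U_{2l})/L,\qquad q_2=q''.$$

The two quotients $\delta_jU/\ell_j$ are $q_1-\bar\ell q_2/2$ and $q_1+\ell q_2/2$. The two averages $\mu_jU$ are $q_0-h^2q_2/4-\bar\ell q_1/2$ and $q_0-h^2q_2/4+\ell q_1/2$. Hence these two steps contribute to (2) the forms

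$$\begin{aligned}s_I(q,q)&=L\big(q_1^2+\tfrac{h^2}4q_2^2\big),\\ m_I(q,q)&=L\big((q_0-\tfrac{h^2}4q_2)^2+\tfrac{h^2}4q_1^2\big)+\tfrac{h^2}{12}s_I(q,q).\end{aligned}\tag{5}$$

The ratio $L/h$ can be arbitrarily small, so we group the intervals in pairs $K=[z_{4p},z_{4p+4}]=I\cup I'$. Since $\langle\sqrt2\rangle>1/3$, one of any two consecutive values $G(\alpha_l)$ is at most $2/3$. Thus $H=|K|=L+L'\simeq h$.

Let $Q_K$ be the space of real continuous functions that are quadratic on $I$ and on $I'$. Let $S_K$ be the space of real continuous functions that are linear on each quarter of $K$. Both have dimension five. Put $s_K=s_I+s_{I'}$ and $m_K=m_I+m_{I'}$.

**Lemma 4.** There is a linear bijection $J_K:Q_K\to S_K$ that preserves end values, fixes affine functions, and satisfies

$$m_K(1,q)=\int_KJ_Kq,\qquad s_K(x,q)=\int_K(J_Kq)',$$

$$m_K(q,q)\simeq\|J_Kq\|_K^2,\qquad s_K(q,q)\simeq\|(J_Kq)'\|_K^2.$$

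*Proof.* Let $Q_K^0$ and $S_K^0$ be the three-dimensional subspaces with zero end values. Give them the inner products $s_K$ and $\int u'v'$. If $q\in Q_K^0$ has value $b$ at the junction and second derivatives $\gamma,\gamma'$, then

$$s_K(q,q)=\frac{Hb^2}{LL'}+\frac{h^2}4(L\gamma^2+L'\gamma'^2),\qquad m_K(1,q)=\frac{Hb}2-\frac{h^2}4(L\gamma+L'\gamma').$$

So the functional $m_K(1,\cdot)$ on $Q_K^0$ has squared norm $H(LL'+h^2)/4$. The functional $\int_K$ on $S_K^0$ has squared norm $5H^3/64$.

Choose an isometry $O:Q_K^0\to S_K^0$ taking the normalized Riesz representative of the first functional to that of the second. Define $J_K$ to be the identity on affine functions and $\lambda O$ on $Q_K^0$, where

$$\lambda=\Big(\frac{16(LL'+h^2)}{5H^2}\Big)^{1/2}\simeq1.$$

By (5), $m_K(1,q)=\int_Kq$ for affine $q$, and $s_K(x,q)=\int_Kq'$ for every $q$. This proves both identities. It also shows that affine functions are $s_K$-orthogonal to $Q_K^0$, which gives the stiffness equivalence.

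For the mass equivalence, the first identity reduces us to the case $m_K(1,q)=0$. Then $m_K(q,q)\le m_K(q-c,q-c)$, where $c$ is the left end value. On both subintervals $|q_0-c|^2\le Hs_K(q,q)$, so (5) gives $m_K(q,q)\simeq h^2s_K(q,q)$. Since $J_Kq$ has mean zero, we also have $\|J_Kq\|_K\simeq h\|(J_Kq)'\|_K$. ∎

Extend the maps $J_K$ complex-linearly and assemble them. This gives a local bijection $J$ from sequences onto the space $S_h$ of continuous piecewise linear functions on the quartered grid. From now on we regard $s$ and $m$ as forms on $S_h$.

A *cell* is a closed box $T=K_1\times\dots\times K_d$. Define $s_T,m_T$ on $\mathcal S_h=S_h^{\otimes d}$ by the tensor formulas of Section 1.3, and put $s_h=\sum_Ts_T$ and $m_h=\sum_Tm_T$. Tensor products preserve inequalities between nonnegative forms, so

$$s_T(v,\bar v)\simeq\|\nabla v\|_T^2,\qquad m_T(v,\bar v)\simeq\|v\|_T^2.\tag{6}$$

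By Lemma 4, $s_T$ is exact when one argument is affine, and $m_T$ is exact when one argument is constant. Writing $\operatorname{osc}_Tv=\inf_c\|v-c\|_T$, we obtain

$$\begin{aligned}\Big|s_T(u,v)-\int_T\nabla u\cdot\nabla v\Big|&\lesssim\operatorname{osc}_T(\nabla u)\operatorname{osc}_T(\nabla v),\\ \Big|m_T(u,v)-\int_Tuv\Big|&\lesssim\operatorname{osc}_T(u)\operatorname{osc}_T(v).\end{aligned}\tag{7}$$

Call $T$ *interior* if $T\subset\Omega$, and let $\Omega_c$ be the part of $\Omega$ outside the interior cells. Extend $n$ to a bounded Lipschitz function on $\mathbb R^d$, and let $n_T$ be its value at the centre of $T$. On $V_h=\mathcal S_h|_\Omega$ define

$$b_h(u,v)=\sum_{T\subset\Omega}(s_T-k^2n_Tm_T)(u,v)+\int_{\Omega_c}(\nabla u\cdot\nabla v-k^2nuv)+ik\int_{\Gamma_I}uv,$$

$$a_h(u,v)=b_h(u,v)+h^{-1}\int_{\Gamma_D}uv.$$

**The method.** Find $u_h\in V_h$ such that

$$a_h(u_h,v)=F(v):=\int_\Omega fv+\int_{\Gamma_I}gv\qquad\text{for all }v\in V_h.\tag{8}$$

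As a basis, take tensor products of the images under $J$ of the unit sequences, discarding redundant ones near $\Gamma$. The matrix then has the stencil described in Section 1.4. For $n=1$, its rows away from $\Gamma$ are exactly those of $\mathsf S_d-k^2\mathsf M_d$. At cell vertices the unknowns are point values of $u_h$.

## 4. An exact intertwining operator

Let $e_\xi=JE(\xi)\in S_h$. Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to one near zero, and define

$$\kappa(x,y)=\frac1{2\pi}\int\chi(h\xi)\,e_\xi(x)\,e^{-i\xi y}\,d\xi,\qquad \theta(y,y')=m\big(\kappa(\cdot,y),\kappa(\cdot,y')\big).$$

**Lemma 5.**

(a) For $a\in\{0,1\}$ and all integers $b,N\ge0$,
$$|\partial_x^a\partial_y^b\kappa(x,y)|\le C_{b,N}\,h^{-1-a-b}(1+|x-y|/h)^{-N}.$$
The bound with $a=b=0$ also holds for $\theta$.

(b) For $v\in S_h$ of polynomial growth, $s(\kappa(\cdot,y),v)=-\partial_y^2\,m(\kappa(\cdot,y),v)$.

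(c) The integral operators with kernels $\kappa$ and $\theta$ reproduce affine functions. Also $\int\kappa(x,y)\,dx=1$.

*Proof.* For $U=E(\xi)$, the coordinates in (5) are

$$q_1=\frac{i\zeta E_{2l}}{(1-i\ell\zeta/2)(1-i\bar\ell\zeta/2)},\qquad q_2=i\zeta q_1.$$

Lemmas 3 and 4 therefore give $|e_\xi(x)|+h|e_\xi'(x)|\lesssim|e^{i\xi x}|$ for complex $|h\xi|\le1$. The functions $e^{-i\xi x}e_\xi(x)$ and $he^{-i\xi x}e_\xi'(x)$ are thus holomorphic and bounded on this disc, uniformly in $x$. Cauchy's estimates and integration by parts in $\xi$ give (a) for $\kappa$. The bound for $\theta$ then follows from Lemma 4. Lemma 3 gives (b) for compactly supported $v$, and (a) extends it.

Fourier inversion gives $\int\kappa(x,y)e^{i\xi y}dy=\chi(h\xi)e_\xi(x)$. Since $J$ fixes affine functions, $e_\xi(x)=1+i\xi x+O(\xi^2)$ for fixed $x$. Hence $\kappa$ reproduces affine functions.

For affine $p$, Lemma 4 gives $s(\kappa(\cdot,y),p)=p'\int\partial_x\kappa\,dx=0$. By (b), $m(\kappa(\cdot,y),p)$ is affine in $y$.

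For $p=1$ this function equals $\int\kappa\,dx$. It is bounded, hence a constant $A_0$. Integrating $\kappa$ over $[-R,R]^2$ in both orders gives $2RA_0=2R+O(h)$, so $A_0=1$. Consequently $\int\theta(y,y')\,dy'=1$.

Likewise,

$$\int\theta(y,y')(y'-y)\,dy'=m(\kappa(\cdot,y),x)-y$$

is affine and bounded, hence a constant $A_1$. The integrand is antisymmetric in $(y,y')$, so integration over $[-R,R]^2$ gives $2RA_1=O(h^2)$. Thus $A_1=0$. ∎

Let $W$ and $Z$ be the operators on $\mathbb R^d$ with kernels $\prod_r\kappa(x_r,y_r)$ and $\prod_r\theta(x_r,y_r)$, and let $W^t$ be the transpose of $W$. Then $W$ maps into $\mathcal S_h$. For $u\in H^2(\mathbb R^d)$, $f\in L^2(\mathbb R^d)$ and $v\in\mathcal S_h\cap H^1(\mathbb R^d)$, Lemma 5(b) and the definition of $\theta$ give

$$s_h(Wu,v)=m_h(W(-\Delta u),v),\qquad m_h(Wu,Wf)=\int f\,Zu.\tag{9}$$

The first identity has no remainder. This is what removes the pollution.

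**Lemma 6.** Let $\omega>0$ satisfy $\omega(x)\lesssim(1+|x-y|/h)^4\omega(y)$. For $a\in\{0,1\}$ and $b\in\{1,2\}$, with norms over $\mathbb R^d$,

$$\|\omega Wu\|\lesssim\|\omega u\|,\qquad\|\omega\nabla^a(u-Wu)\|\lesssim h^{b-a}\|\omega\nabla^bu\|,$$

$$\|\omega(u-W^tu)\|\lesssim h\|\omega\nabla u\|,\qquad\|\omega(u-Zu)\|\lesssim h^2\|\omega\nabla^2u\|,$$

$$\sum_T\|W(nu)-n_TWu\|_T^2\lesssim h^2\|u\|^2.$$

*Proof.* We have $\|\omega\,v(\cdot+t)\|\lesssim(1+|t|/h)^4\|\omega v\|$. With Lemma 5(a) and Minkowski's inequality, this gives the first bound.

For the next three, Lemma 5(c) allows us to subtract from $u(x+t)$ its Taylor polynomial of degree $b-1$ at $x$. We take $b=1$ for $W^t$ and $b=2$ for $Z$. The remainder is at most $|t|^b\int_0^1|\nabla^bu(x+\sigma t)|\,d\sigma$, and the same argument applies.

For the last bound, use $|n(y)-n_T|\lesssim h+|x-y|$ for $x\in T$. ∎

**Corollary 7.** Let $U$ solve $U_{tt}=\Delta U$ on $\mathbb R^d$ with data in $H^2\times H^1$. Let $U_h(t)\in\mathcal S_h\cap H^1$ solve $m_h(\partial_t^2U_h,v)+s_h(U_h,v)=0$ for all $v$ in that space. Then

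$$\sup_{t\in\mathbb R}\|\nabla_{t,x}(U-U_h)(t)\|\lesssim\|\nabla_{t,x}(U-U_h)(0)\|+h\|\nabla\nabla_{t,x}U(0)\|.$$

*Proof.* By (9), $WU$ solves the semidiscrete equation. So $U_h-WU$ conserves the discrete energy, which is equivalent to the usual energy by (6). Lemma 6 bounds the energy norm of $U-WU$ by $Ch\|\nabla\nabla_{t,x}U(t)\|$, which is constant in time. ∎

## 5. A boundary-layer estimate

The identity (9) is unavailable next to $\Gamma$. To compensate, we show that a layer of width $1/k$ carries energy at most $O(1/k)$ times the squared norm of the data.

Let $\rho(x)=\operatorname{dist}(x,\mathbb R^d\setminus\Omega)$. Let $w$ be the mollification, with radius $1/k$, of $1+k^{1/2}\max(2,k\rho)^{-4}$. Then

$$w^2\simeq1+k(1+k\rho)^{-8},\qquad|\nabla^jw|\lesssim k^jw,\qquad 1\le w\le w_\Gamma\simeq k^{1/2},$$

and $w$ equals the constant $w_\Gamma$ on $\{\rho\le1/k\}$. If $kh\le1$, Lemma 6 applies to both $w$ and $1/w$. Define

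$$\|v\|_{j,\omega}^2=\sum_{a=0}^jk^{2(j-a)}\|\omega\nabla^av\|^2,$$

$$D=\|f/w\|+\|g\|_{\Gamma_I},\qquad M_w=D+k^{-1/2}\|g\|_{H^{1/2}(\Gamma_I)}\le M(f,g).$$

We use the trace inequality

$$\|v\|_\Gamma^2\lesssim\epsilon^{-1}\|v\|^2+\epsilon\|\nabla v\|^2,\qquad0<\epsilon\le1.\tag{10}$$

With $\epsilon=1/k$ it gives $k\|v\|_\Gamma\lesssim\|v\|_{1,w}$ and $\|v\|_\Gamma\lesssim\|v\|_{1,1/w}$. In particular,

$$|F(v)|\lesssim k^{-1}D\,\|v\|_{1,w}.\tag{11}$$

We also use classical elliptic regularity on the domains considered [8, 14]. If $v\in H^1(\Omega)$ vanishes on $\Gamma_D$ and the right side below is finite, then

$$\|v\|_{H^2}\lesssim\|\Delta v\|+\|v\|_{H^1}+\|\partial_\nu v\|_{H^{1/2}(\Gamma_I)}.\tag{12}$$

By (NT), the Fredholm alternative and (12), problem (1) has a unique solution $u\in H^2(\Omega)$. Put $B^2=\int_\Gamma(|\nabla u|^2+k^2|u|^2)$.

**Lemma 8.** $k^2\|wu\|^2\lesssim k^{-1}\|f\|^2+\|u\|_E^2+B^2$.

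*Proof.* There are finitely many nonnegative functions $t\in C^\infty(\overline\Omega)$ whose minimum is $\lesssim\rho$ and which satisfy $|\nabla t|=1$ where $t$ is small. For a flat face, take the distance to its plane. For a smooth boundary component, take the distance to it, continued smoothly as a positive function.

Fix one such $t$. Put $r=t+1/k$, $\phi=-2\log(kr)$ and $v=e^\phi u$. Then $|\nabla^j\phi|\lesssim k^j$ for $j\ge1$, and $|\nabla v|+k|v|\lesssim|\nabla u|+k|u|$. We follow the standard Carleman computation. With

$$V=k^2n+|\nabla\phi|^2,\qquad Av=2\nabla\phi\cdot\nabla v+(\Delta\phi)v,$$

the equation reads $(\Delta+V)v-Av=-e^\phi f$. Squaring and integrating by parts gives

$$\begin{aligned}\tfrac12\|f\|^2&\ge-\operatorname{Re}\int_\Omega(\Delta v+Vv)\overline{Av}\\&=\int_\Omega\Big(2\nabla^2\phi(\nabla v,\nabla\bar v)+\big(\nabla V\cdot\nabla\phi-\tfrac12\Delta^2\phi\big)|v|^2\Big)+R_\Gamma .\end{aligned}$$

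The boundary terms satisfy

$$|R_\Gamma|\lesssim\int_\Gamma\Big(|\nabla\phi||\nabla v|^2+|\Delta\phi||v||\nabla v|+\big(|\nabla\Delta\phi|+|V||\nabla\phi|\big)|v|^2\Big)\lesssim kB^2.$$

Since $|\nabla t|=1+O(r)$ and $1/k\le r\lesssim1$,

$$\nabla^2\phi=2r^{-2}\nabla t\otimes\nabla t+O(k),\qquad\nabla V\cdot\nabla\phi=16r^{-4}+O(k^3),\qquad\Delta^2\phi=12r^{-4}+O(k^3).$$

Consequently $\int r^{-4}|v|^2\lesssim\|f\|^2+k\|u\|_E^2+kB^2$. Now $r^{-4}|v|^2=k^4(1+kt)^{-8}|u|^2$. Divide by $k$ and sum over the functions $t$. ∎

**Proposition 9.** Under (NT), $\|u\|_{1,w}+B\lesssim D$ and $\|u\|_{2,w}\lesssim kM_w$.

*Proof.* Put $N=\|u\|_{1,w}$. Test (1) with $\omega^2\bar u$, where $\omega=1$ or $\omega=w$. Since $w^2\lesssim k$, (11) gives $|F(\omega^2\bar u)|\lesssim DN$ and $k|F(\bar u)|\lesssim DN$. Taking real and imaginary parts yields

$$\|u\|_{1,\omega}^2\lesssim k^2\|\omega u\|^2+DN,\qquad k^2\|u\|_{\Gamma_I}^2+\|\partial_\nu u\|_{\Gamma_I}^2\lesssim D^2+DN.\tag{13}$$

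Fix a vector field $X\in C_c^\infty(\mathbb R^d)$ with $X\cdot\nu\ge c>0$ on $\Gamma_I$ and $X=-\nu$ on $\Gamma_D$. Rellich's identity gives

$$-2\operatorname{Re}\int_\Omega f\,X\cdot\nabla\bar u=\int_\Gamma\Big(2\operatorname{Re}(\partial_\nu u\,X\cdot\nabla\bar u)+X\cdot\nu\,(k^2n|u|^2-|\nabla u|^2)\Big)+O(\|u\|_E^2).$$

The left side is $O(DN)$. On $\Gamma_D$ the integrand equals $-|\nabla u|^2$. On $\Gamma_I$ it is at most $-\frac c2|\nabla u|^2+C(|\partial_\nu u|^2+k^2|u|^2)$. Hence

$$B^2\lesssim\|u\|_E^2+D^2+DN.$$

Combine this with (13), Lemma 8 and $k^{-1}\|f\|^2\lesssim D^2$. Absorbing $DN$ gives

$$N+B\lesssim k\|u\|+D.\tag{14}$$

Let $\varphi$ solve (1) with data $(\bar u,0)$. By (14) and (NT), $\|\varphi\|_{1,w}\lesssim\|u\|$. Symmetry of the weak formulation and (11) give

$$\|u\|^2=F(\varphi)\lesssim k^{-1}D\|u\|.$$

With (14), this proves the first claim.

For the second, apply (12) to $wu$. We have $\|\Delta(wu)\|\lesssim\|wf\|+kN\lesssim kD$. On $\Gamma_I$ we have $\partial_\nu(wu)=w_\Gamma g-ikwu$, whose $H^{1/2}$ norm is $\lesssim k^{1/2}\|g\|_{H^{1/2}}+kN$. ∎

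## 6. Proof of Theorem 2

Take $kh$ so small that all cells have diameter at most $1/k$. Every non-interior cell then lies in $\{\rho\le1/k\}$, where $w$ is constant. Define

$$|||v|||^2=\|v\|_{1,w}^2+kh^{-1}\|v\|_{\Gamma_D}^2.$$

Let $I_h$ be nodal interpolation into $\mathcal S_h$. For $v\in\mathcal S_h$ and a Lipschitz function $\lambda$ with centre value $\lambda_T$, inverse inequalities give

$$\|I_h(\lambda v)-\lambda_Tv\|_T+h\|\nabla(I_h(\lambda v)-\lambda_Tv)\|_T\lesssim h\|\nabla\lambda\|_{L^\infty(T)}\|v\|_T.\tag{15}$$

Let $a(u,v)=\int_\Omega(\nabla u\cdot\nabla v-k^2nuv)+ik\int_{\Gamma_I}uv$. Both $|a(u,v)|$ and $|b_h(u,v)|$ are $\lesssim\|u\|_{1,w}\|v\|_{1,1/w}$.

### 6.1 Consistency

Ordinary interpolation would give a factor $kh$ in (16) below. The next lemma gains the full power of $k$ that the Helmholtz resolvent loses.

**Lemma 10.** For each solution $u$ of (1) there is $\Pi u\in V_h$ with $\|u-\Pi u\|_{1,w}\lesssim khM_w$, $|||\Pi u|||\lesssim M_w$, and

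$$|a_h(\Pi u,v)-F(v)|\lesssim h\,M_w\,|||v|||\qquad\text{for all }v\in V_h.\tag{16}$$

*Proof.* Let $\mathcal E$ be Stein's extension operator, which is bounded on $L^2$, $H^1$ and $H^2$. With $X$ as in Proposition 9, put

$$\tilde u=w^{-1}\mathcal E(wu),\qquad\tilde f=-\Delta\tilde u-k^2n\tilde u,\qquad\psi=(w/w_\Gamma)^2X\cdot\nabla\tilde u.$$

Since $w^2\simeq k$ outside $\Omega$, Proposition 9 gives, with norms over $\mathbb R^d$,

$$\|\tilde u\|_{2,w}+\|\psi\|_{1,w}\lesssim kM_w,\qquad k\|\tilde u\|+\|\tilde f/w\|+\|\psi\|_{1,1/w}\lesssim M_w.\tag{17}$$

Define $\Pi u=W(\tilde u+h\psi)|_\Omega$. Lemma 6 and (17) give the bound on $u-\Pi u$. By Green's formula,

$$a_h(\Pi u,v)-F(v)=\big[b_h(W\tilde u,v)-a(u,v)\big]+h\,b_h(W\psi,v)+\int_{\Gamma_D}R_Dv,\tag{18}$$

where

$$R_D=h^{-1}\Pi u+\partial_\nu u=h^{-1}(W\tilde u-\tilde u)+(W\psi-\psi)\quad\text{on }\Gamma_D.$$

*The last two terms.* The middle term of (18) is $\lesssim hM_w\|v\|_{1,w}$ by (17) and Lemma 6. Next apply (10), with $\epsilon=h$, to $w$ times the last expression for $R_D$. Lemma 6 gives $w_\Gamma\|R_D\|_{\Gamma_D}\lesssim h^{1/2}kM_w$, that is,

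$$\|R_D\|_{\Gamma_D}\lesssim(kh)^{1/2}M_w.$$

Since $\|v\|_{\Gamma_D}\le(h/k)^{1/2}|||v|||$, the last term of (18) satisfies (16). Also $\|\Pi u\|_{\Gamma_D}\le h(B+\|R_D\|_{\Gamma_D})\lesssim hM_w$, so $|||\Pi u|||\lesssim M_w$.

For the bracket in (18), split $v=v_1+v_2$, where

$$v_2=I_h(\lambda v),\qquad\lambda=\min(1,(k\rho-1)_+).$$

Then $v_2$ vanishes on non-interior cells, and $v_1$ is supported in $\{\rho\le3/k\}$, where $w^2\simeq k$. By (15),

$$\|v_2\|_{1,w}+k\|v_1\|_{1,1/w}\lesssim\|v\|_{1,w}.$$

*The boundary layer.* We have

$$\operatorname{osc}_T(\nabla W\tilde u)\lesssim\|\nabla(W\tilde u-\tilde u)\|_T+h\|\nabla^2\tilde u\|_T.\tag{19}$$

By (7), the mass error on an interior cell, including the freezing of $n$, is $\lesssim k^2h\|W\tilde u\|_T\|v_1\|_{H^1(T)}$. Therefore (7), (19) and Lemma 6 give

$$|(b_h-a)(W\tilde u,v_1)|+|a(W\tilde u-u,v_1)|\lesssim h\|\tilde u\|_{2,w}\|v_1\|_{1,1/w}\lesssim hM_w\|v\|_{1,w}.$$

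*The interior.* Extend $v_2$ by zero. Then $a(u,v_2)=\int\tilde fv_2$, and (9) gives

$$\begin{aligned}b_h(W\tilde u,v_2)-a(u,v_2)={}&\Big[m_h(W\tilde f,v_2)-\int(W\tilde f)v_2\Big]+\int\tilde f\,(W^tv_2-v_2)\\&+k^2\sum_Tm_T\big(W(n\tilde u)-n_TW\tilde u,\,v_2\big).\end{aligned}$$

By (6), (7), Lemma 6 and (17), its modulus is

$$\lesssim h\|\tilde f/w\|\,\|w\nabla v_2\|+k^2h\|\tilde u\|\,\|v_2\|\lesssim hM_w\|v\|_{1,w}.$$

This proves (16). ∎

### 6.2 Stability and the energy error

For $e\in V_h$ put $\|e\|_*=\sup_{0\ne v\in V_h}|a_h(e,v)|/|||v|||$. We claim that, for sufficiently small $kh$,

$$|||e|||\lesssim k\|e\|_*.\tag{20}$$

First take $v=I_h(w^2\bar e)$. On non-interior cells it equals $w_\Gamma^2\bar e$. On interior cells use (6) and (15). Young's inequality then gives

$$\operatorname{Re}a_h(e,v)\ge c|||e|||^2-Ck^2\|we\|^2,\qquad|||v|||\lesssim k|||e|||.$$

Hence

$$|||e|||\lesssim k\|e\|_*+k\|we\|.\tag{21}$$

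Next let $\varphi$ solve (1) with data $(w^2\bar e,0)$. For these data $M_w=\|we\|$. Lemma 10 and the symmetry of $a_h$ give

$$\|we\|^2\le|a_h(e,\Pi\varphi)|+Ch\|we\|\,|||e|||\lesssim\|we\|\big(\|e\|_*+h|||e|||\big).$$

Inserting this in (21) yields $|||e|||\lesssim k\|e\|_*+kh|||e|||$, which proves (20).

By (20), the square system (8) is uniquely solvable. By (11) and (20), $|||u_h|||\lesssim D$, which is the stability bound. By (16), $\|u_h-\Pi u\|_*\lesssim hM_w$, so

$$|||u_h-\Pi u|||\lesssim khM_w.\tag{22}$$

Together with Lemma 10, this proves the energy error bound.

### 6.3 The $L^2$ error

Now let $n=1$ and $\Gamma_D=\emptyset$. In Lemma 10 we may then take $\psi=0$, so that $\Pi u=W\tilde u$. Put $\varepsilon=\|u-u_h\|$, and let $\varphi$ solve (1) with data $(\overline{u-u_h},0)$. Define $\tilde\varphi$ and $\tilde f_\varphi$ as in Lemma 10.

Apply (16) to $\varphi$ with test function $u_h-\Pi u$. Using (8) and (22), we obtain

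$$\varepsilon^2=a(u-u_h,\varphi)=\Lambda+O(kh^2M_w\varepsilon),$$

where

$$\Lambda=a(\tilde u-W\tilde u,\tilde\varphi-W\tilde\varphi)+(a_h-a)(W\tilde u,W\tilde\varphi).$$

Let $\Lambda_\infty$ be the same expression with $a$ and $a_h$ replaced by the whole-space forms $\int_{\mathbb R^d}(\nabla u\cdot\nabla v-k^2uv)$ and $s_h-k^2m_h$. The difference $\Lambda-\Lambda_\infty$ involves only $\Gamma$ and non-interior cells, where $w^2\simeq k$. By (7), (10), (19) and Lemma 6,

$$|\Lambda-\Lambda_\infty|\lesssim k^{-1}h^2\|\tilde u\|_{2,w}\|\tilde\varphi\|_{2,w}\lesssim kh^2M_w\varepsilon.$$

Expanding $\Lambda_\infty$ and using both identities in (9) gives

$$\Lambda_\infty=\int\tilde f\,(\tilde\varphi-W\tilde\varphi)+\int\tilde f_\varphi\,(Z\tilde u-W\tilde u).$$

By Lemma 6 and (17),

$$|\Lambda_\infty|\lesssim h^2\big(\|\tilde f/w\|\,\|\tilde\varphi\|_{2,w}+\|\tilde f_\varphi/w\|\,\|\tilde u\|_{2,w}\big)\lesssim kh^2M_w\varepsilon.$$

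Thus $k\varepsilon\lesssim(kh)^2M_w$, and Theorem 2 is proved. ∎

## 7. Proof of Theorem 3

Let $A$ commute with translations by $N\mathbb Z^d$. Group the unknowns by period cells. Then $A$ becomes a square matrix $\mathcal A(\sigma)$ of Laurent polynomials in the shifts $\sigma_1,\dots,\sigma_d$. Put $P=\det\mathcal A$.

If $AU=0$, multiplication by the adjugate shows that $P(\sigma)$ annihilates the sequence $(U_{Nj})_j$. Multiply this relation by $e^{-iNh_*\xi\cdot j}$ and apply a translation-invariant mean on $\ell^\infty(\mathbb Z^d)$. By hypothesis, $U_{Nj}e^{-iNh_*\xi\cdot j}$ has nonzero mean. Hence

$$P(e^{iNh_*\xi_1},\dots,e^{iNh_*\xi_d})=\sum_\gamma p_\gamma e^{iNh_*\gamma\cdot\xi}=0\qquad\text{for }|\xi|=k.$$

Suppose $P\ne0$. Choose orthonormal vectors $a,b$ such that the finitely many numbers $\gamma\cdot b$ with $p_\gamma\ne0$ are distinct. Put $\xi=k(a\cos t+b\sin t)$. The sum is entire in $t$, so it vanishes for all complex $t$. But for $t=i\tau$ with $\tau\to\infty$, the term with the smallest $\gamma\cdot b$ dominates all the others. This is a contradiction.

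Thus $\det\mathcal A=0$. After clearing denominators, $\mathcal A$ has a nonzero null vector of Laurent polynomials. Its coefficients give a finitely supported null vector of $A$. ∎

## References

1. I. Babuška, F. Ihlenburg, E. T. Paik, S. A. Sauter, A generalized finite element method for solving the Helmholtz equation in two dimensions with minimal pollution, *Comput. Methods Appl. Mech. Engrg.* 128 (1995).
2. I. Babuška, S. A. Sauter, Is the pollution effect of the FEM avoidable for the Helmholtz equation considering high wave numbers?, *SIAM J. Numer. Anal.* 34 (1997).
3. J. W. Barrett, C. M. Elliott, Finite element approximation of the Dirichlet problem using the boundary penalty method, *Numer. Math.* 49 (1986).
4. D. Baskin, E. A. Spence, J. Wunsch, Sharp high-frequency estimates for the Helmholtz equation and applications to boundary integral equations, *SIAM J. Math. Anal.* 48 (2016).
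5. H. Chen, P. Lu, X. Xu, A hybridizable discontinuous Galerkin method for the Helmholtz equation with high wave number, arXiv:1207.3419.
6. P. Cummings, X. Feng, Sharp regularity coefficient estimates for complex-valued acoustic and elastic Helmholtz equations, *Math. Models Methods Appl. Sci.* 16 (2006).
7. S. Darlington, The potential analogue method of network synthesis, *Bell System Tech. J.* 30 (1951).
8. M. Dauge, *Elliptic Boundary Value Problems on Corner Domains*, Springer, 1988.
9. Y. Du, H. Wu, Preasymptotic error analysis of higher order FEM and CIP-FEM for Helmholtz equation with high wave number, *SIAM J. Numer. Anal.* 53 (2015).
10. Q. Feng, B. Han, M. Michelle, Sixth order compact finite difference method for 2D Helmholtz equations with singular sources and reduced pollution effect, arXiv:2112.07154.
11. J. Galkowski, M. Meliani, E. A. Spence, The $hp$-FEM does not suffer from the pollution effect for piecewise-smooth Helmholtz problems with Gevrey regularity at boundaries, arXiv:2607.16073.
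12. J. Galkowski, E. A. Spence, Sharp preasymptotic error bounds for the Helmholtz $h$-FEM, arXiv:2301.03574.
13. I. G. Graham, O. R. Pembery, E. A. Spence, The Helmholtz equation in heterogeneous media: a priori bounds, well-posedness, and resonances, *J. Differential Equations* 266 (2019).
14. P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.
15. M. N. Guddati, V. Druskin, A. Vaziri Astaneh, Exponential convergence through linear finite element discretization of stratified subdomains, arXiv:1507.05038.
16. F. Ihlenburg, I. Babuška, Finite element solution of the Helmholtz equation with high wave number, Part II, *SIAM J. Numer. Anal.* 34 (1997).
17. J. M. Melenk, S. Sauter, Wavenumber explicit convergence analysis for Galerkin discretizations of the Helmholtz equation, *SIAM J. Numer. Anal.* 49 (2011).
18. D. Peterseim, Eliminating the pollution effect in Helmholtz problems by local subscale correction, arXiv:1411.7512.
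19. A. H. Schatz, An observation concerning Ritz–Galerkin methods with indefinite bilinear forms, *Math. Comp.* 28 (1974).
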